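\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\let\le\leqslant
\let\ge\geqslant
\let\mf\mathfrak
\let\eps\varepsilon
\let\ph\varphi
\newcommand\g{\mf g}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\teps{\tilde\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[Generic elements and commensurated subgroups]
{Generic elements and commensurated subgroups of arithmetic groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simply connected absolutely almost simple group over a global field $K$.
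The Margulis--Zimmer conjecture predicts that, in higher rank, every infinite
commensurated subgroup of an $S$-arithmetic subgroup of $G(K)$ is $S'$-arithmetic for some
$S'\subseteq S$. We prove the conjecture when $K$ has positive characteristic and the
$K$-rank of $G$ is at least $2$. There are no restrictions on the characteristic or on the
set $S$. For example, a commensurated subgroup of $\SL_3(\F_q[t])$ is finite or has finite
index. The proof extracts root unipotents from a commensurated subgroup by means of one
commutator with the generic element of $G$.
\end{abstract}

\maketitle

\section*{Introduction}

In this article we prove the Margulis--Zimmer conjecture over global function fields for all
groups of relative rank at least 2. Let $G$ be a connected, simply connected, absolutely almost
simple group over a global field $K$. Let $S$ be a nonempty set of places of $K$ containing the
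archimedean ones, and let $R_S$ be the ring of $S$-integers. A subgroup $\Gamma\le G(K)$ is
\emph{$S$-arithmetic} if it is commensurable with $G(R_S)$. A subgroup $\Lambda$ is
\emph{commensurated} by $\Gamma$ if it is commensurable with all its $\Gamma$-conjugates.

\begin{defn}
The commensurated subgroups of an $S$-arithmetic group $\Gamma$ have the \emph{standard
description} if every infinite subgroup $\Lambda\le\Gamma$ commensurated by $\Gamma$ is
$S'$-arithmetic for some $S'\subseteq S$.
\end{defn}

The conjecture of Margulis and Zimmer asserts that the standard description holds whenever
$\sum_{v\in S}\operatorname{rank}_{K_v}G\ge2$, see~\cite{ShalomWillis}. It strengthens the
normal subgroup theorem of Margulis. We prove it for
$$
\operatorname{char}K>0,\qquad \operatorname{rank}_KG\ge2 .
$$
In fact Theorem~\ref{main} describes all subgroups of $G(K)$ commensurated by $\Gamma$, whether or
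not they lie in $\Gamma$. The rank condition is automatic for the types $B_l$ ($l\ge3$),
$C_l$ ($l\ge4$), $D_l$ ($l\ge6$), $E_7$, $E_8$, $F_4$ and $G_2$. For these types the function
field case of the conjecture is therefore settled completely. Groups of $K$-rank $0$ or $1$ are
not covered by our method.

Much is known over number fields. Early results are due to Venkataramana,
see~\cite{VenkyDense,LubotzkyZimmer}. Shalom and Willis~\cite{ShalomWillis} proved the conjecture
for Chevalley groups over number fields, with a restriction in the case of $\SL_2$. They also
treated groups of rational points. Recently Shalom, Venkataramana and Willis~\cite{SVW} proved
it for all isotropic groups over number fields whose archimedean rank is at least~2. The
approach of~\cite{ShalomWillis} shows that a group such as $\SL_3(\Z)$ normalizes a compact open
subgroup in any totally disconnected locally compact group to which it maps. This is false in
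positive characteristic, since $\SL_3(\F_q[t])$ is a lattice in the totally disconnected group
$\SL_3(\F_q((t^{-1})))$. We know of no earlier proof of the conjecture even for this lattice.

Our starting point is Stepanov's proof~\cite{Stepanov} of the normal structure theorem for
Chevalley groups, extended to isotropic groups in~\cite{StavStep}. He constructs one ``good''
unipotent element for the generic element $g$ of $G$, such that their commutator lies in a
parabolic subgroup. Then $g$ is specialized to the elements of a normal subgroup. Either some
specialization yields a root unipotent, or the subgroup lies in a proper closed subscheme.

For a commensurated subgroup $\Lambda$ there is an obstacle. The commutator of $x\in\Gamma$ with
$h\in\Lambda$ is known to lie in $\Lambda$ only for $h$ in a subgroup of finite index that depends
on $x$, whereas a good element $x$ usually depends on $h$. We take $x$ in the highest root
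subgroup. Then $x$ is constant, and it is the parabolic subgroup that moves with $g$. Outside a
proper closed subscheme, the commutator specializes to an element $c\in\Lambda$ that acts with
infinite order on a unipotent group. This property survives when $c$ is replaced by a power. So
all further losses of finite index are harmless, and $\Lambda$ contains infinitely many root
unipotents.

The plan of passing from unipotents in $\Lambda$ to an arithmetic subgroup of $\Lambda$ goes back
to Venkataramana. It rests on a generation theorem of Vaserstein, Tits and Raghunathan. In
characteristic $p$ the passage requires new arguments, because the integral points of a root
subgroup form an infinite dimensional $\F_p$-space. An infinite subgroup of this space may have
infinite index, and a subgroup of finite index need not contain a congruence subgroup. These two
difficulties are resolved by the level computation in Section~\ref{LevelSec}.

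\section{Notation}

The group commutator is $(a,b)=aba^{-1}b^{-1}$. Square brackets denote the Lie bracket. For
subgroups $A,B$ of a group we write $A\lesssim B$ if $A\cap B$ has finite index in $A$. This
relation is transitive and is preserved by homomorphisms. In an abelian group, $A_1\lesssim B$ and
$A_2\lesssim B$ imply $A_1+A_2\lesssim B$. If $x_1,\dots,x_m$ commensurate $\Lambda$, then
$\Lambda_1=\Lambda\cap\bigcap_i x_i^{-1}\Lambda x_i$ has finite index in $\Lambda$, and
\begin{equation}\label{basic}
(x_i,h),\ (h,x_i)\in\Lambda\qquad\text{for all }h\in\Lambda_1\text{ and all }i.
\end{equation}

From now on $K$ is a global field of characteristic $p>0$, and $k$ is the algebraic closure of
$\F_p$ in $K$. The field $k$ is finite. The completion at a place $v$ is $K_v$, and $\mf o_v$ is
its valuation ring. For a nonempty, possibly infinite, set $S$ of places put
$$
R_S=\{a\in K\mid a\in\mf o_v\text{ for all }v\notin S\},\qquad R_w=R_{\{w\}}.
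$$
Nonzero ideals of $R_S$ have finite index. The ring $R_w$ is a finitely generated $\F_p$-algebra,
discrete and cocompact in $K_w$. A statement holds for \emph{virtually all} $a\in R_S$ if it holds
on an additive subgroup of finite index.

A \emph{$w$-lattice} in a finite dimensional $K$-space is a finitely generated $R_w$-submodule
that spans the space. Any two $w$-lattices are commensurable. They form a base of neighbourhoods
of zero for the \emph{$w$-congruence topology}, in which $K$ is a topological ring. Hence the
$K$-points of any affine $K$-variety carry this topology, and $K$-morphisms are continuous.

Throughout, $G\le\GL_n$ is a connected, simply connected, absolutely almost simple $K$-group of
$K$-rank $r\ge2$. For a subring $R$ of $K$ or $K_v$ we put $G(R)=G\cap\GL_n(R)$. Every
$S$-arithmetic group is commensurated by $G(K)$.

\section{Relative root subgroups}

The facts recalled here can be found in~\cite{BorelTits}, \cite[\S3.3 and \S C.2]{CGP}
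and~\cite{PetrovStavrova}. Let $T$ be a maximal $K$-split torus of $G$, let $Z$ be its
centralizer, and let $\Phi$ be the relative root system. The root spaces $\g_\alpha$ are vector
spaces over $K$. Put $\Phi_0=\{\alpha\in\Phi\mid2\alpha\notin\Phi\}$. This is a reduced
irreducible root system. It equals $\Phi$ unless $\Phi=BC_r$, in which case $\Phi_0=C_r$. The words
``long'' and ``short'' refer to $\Phi_0$, and if there is only one length, all roots are long. The
system $B_2=C_2$ counts as being of type $C$.

The root subgroup $U_\alpha$ has Lie algebra $\g_\alpha\oplus\g_{2\alpha}$. For $\alpha\in\Phi_0$
there is a unique $T$-equivariant isomorphism $x_\alpha$ from the vector group $\g_\alpha$ onto
$U_\alpha$ whose differential is the identity. For $\alpha\notin\Phi_0$ we identify
$U_\alpha/U_{2\alpha}$ with $\g_\alpha$ in the same way. For linearly independent
$\alpha,\beta\in\Phi_0$ we have
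\begin{equation}\label{Chev}
\bigl(x_\alpha(y),x_\beta(z)\bigr)=
\prod_{i,j>0,\ i\alpha+j\beta\in\Phi_0}x_{i\alpha+j\beta}\bigl(N_{ij}(y,z)\bigr).
\end{equation}
The polynomial map $N_{ij}$ is homogeneous of degree $i$ in $y$ and of degree $j$ in $z$, and
$N_{11}(y,z)=[y,z]$.

We call $(\gamma,\beta)$ a \emph{basic pair} if $\gamma,\beta\in\Phi_0$, the root $\gamma$ is long,
and $\langle\beta,\gamma^\vee\rangle=-1$. Its \emph{type} is the type $A_2$, $B_2$ or $G_2$ of
$\Phi\cap(\Z\gamma+\Z\beta)$. If $\Phi_0=C_r$, then all basic pairs have type $B_2$. Otherwise
every long root is the first member of a basic pair of type $A_2$. For a basic pair we write
$q(y,z)=\bigl(x_\gamma(y),x_\beta(z)\bigr)$. In type $B_2$ we put $Q=N_{12}$, so that
\begin{equation}\label{B2}
q(y,z)=x_{\gamma+\beta}([y,z])\,x_{\gamma+2\beta}\bigl(Q(y,z)\bigr).
\end{equation}

The next two lemmas make it unnecessary to invert any structure constants.

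\begin{lem}\label{sl2}
Let $\alpha\in\Phi_0$ and $0\ne e\in\g_\alpha$.
\begin{enumerate}
\item There is $f\in\g_{-\alpha}$ such that $\ad e\colon\g_\beta\to\g_{\alpha+\beta}$ and
$\ad f\colon\g_{\alpha+\beta}\to\g_\beta$ are mutually inverse whenever $\beta\in\Phi$,
$\langle\beta,\alpha^\vee\rangle=-1$ and $\beta-\alpha\notin\Phi$. This applies in particular to
every basic pair $(\alpha,\beta)$.
\item If $(\gamma,\alpha)$ is a basic pair of type $B_2$, then $y\mapsto Q(y,e)$ is a linear
bijection $\g_\gamma\to\g_{\gamma+2\alpha}$.
\end{enumerate}
\end{lem}

\begin{proof}
By~\cite[7.2]{BorelTits} or~\cite[Theorem~C.2.30]{CGP}, the torus $T$ and the one-parameter group
$t\mapsto x_\alpha(te)$ lie in a split semisimple $K$-subgroup with root system $\Phi_0$. Hence
some $K$-homomorphism $\SL_2\to G$ restricts to $\alpha^\vee$ on the diagonal torus and sends the
elementary matrices to $x_\alpha(te)$ and $x_{-\alpha}(tf)$, for a suitable $f$. The element
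$[e,f]$ acts on $\g_\beta$ as the scalar $\langle\beta,\alpha^\vee\rangle$. In (1) neither
$\beta-\alpha$ nor its reflection $\beta+2\alpha$ is a root. So $[f,[e,z]]=z$ on $\g_\beta$ and
$[e,[f,z]]=z$ on $\g_{\alpha+\beta}$.

For (2), the element $m=x_{-\alpha}(-f)x_\alpha(e)x_{-\alpha}(-f)$ represents the reflection in
$\alpha$, so $\Ad(m)$ maps $\g_\gamma$ bijectively onto $\g_{\gamma+2\alpha}$. For $y\in\g_\gamma$,
formula~\eqref{B2} gives $\Ad(x_\alpha(e))y=y-[y,e]-Q(y,e)$. The operator $\Ad(x_{-\alpha}(-f))$
fixes $y$ and does not change the component of this sum in $\g_{\gamma+2\alpha}$. Therefore
$\Ad(m)y=-Q(y,e)$.
\end{proof}

\begin{lem}\label{separate}
Let $(\gamma,\beta)$ be a basic pair and $s\in K\smallsetminus k$. There are a nonzero
$\sigma\in\F_p[s]$ and a finite set $D\subseteq\F_p[s]$ with the following property. For all
$y\in\g_\gamma$ and $z\in\g_\beta$, the group generated by the elements $q(dy,d'z)$ with
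$d,d'\in D$ contains $x_{\gamma+\beta}(\sigma[y,z])$. In type $B_2$ it also contains
$x_{\gamma+2\beta}(\sigma Q(y,z))$.
\end{lem}

\begin{proof}
The factors of $q$ are indexed by $(1,1)$ and by some of the pairs $(1,2)$, $(1,3)$, $(2,3)$.
Start with $\tilde q=q$. For each of the last three pairs $(i,j)$ that occurs, in this order,
replace $\tilde q(y,z)$ by
$$
\tilde q(y,s^iz)\,\tilde q(s^jy,z)^{-1}.
$$
The components remain bihomogeneous of the same degrees. The step removes the $(i,j)$-component
and multiplies the $(1,1)$-component by $s^i-s^j\ne0$. Only the factors $(1,1)$ and $(1,2)$ can
fail to commute, and their commutator lies in the factor $(2,3)$. So a removed component does not
reappear, and we end with $x_{\gamma+\beta}(\sigma[y,z])$. In type $B_2$, divide $q(\sigma y,z)$ by
this element.
\end{proof}

Fix an order on $\Phi$, and let $U$ and $U^-$ be the groups generated by the positive and the
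negative root subgroups. As a $K$-variety, each is the product of its subgroups $U_\alpha$ with
$\alpha/2\notin\Phi$. Let $n_0\in G(K)$ represent the longest element of the relative Weyl group.
The big cell $\Omega=Un_0ZU$ is open in $G$, and multiplication gives a $K$-isomorphism
$U\times Z\times U\cong\Omega$.

\section{Basic reductions}

Here we collect known facts which reduce the theorem to a statement about root subgroups. Let
$\Gamma$ be an $S$-arithmetic group. Clearing denominators, we see that for $\alpha\in\Phi_0$ and
$y\in\g_\alpha$
\begin{equation}\label{inGamma}
x_\alpha(ay)\in\Gamma\quad\text{for virtually all }a\in R_S.
\end{equation}
In the same way, the set of all $y$ with $x_\alpha(y)\in\Gamma$ lies in a finitely generated
$R_S$-module. Each $U_\alpha$, $\alpha\in\Phi$, is an affine space over $K$, so
$\Gamma\cap U_\alpha(K)$ is Zariski dense in $U_\alpha$. Thus $\Gamma$ is Zariski dense in $G$.

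\begin{lem}\label{dense}
An infinite subgroup of $G(K)$ commensurated by $\Gamma$ is Zariski dense in $G$, and so are its
subgroups of finite index.
\end{lem}

\begin{proof}
The Zariski closures of commensurable groups have the same identity component. In our case this
component has positive dimension and is normalized by $\Gamma$, hence by $G$.
\end{proof}

The following description of overgroups is standard; compare Venkataramana's argument
in~\cite{LubotzkyZimmer}. We give the proof for completeness.

\begin{lem}\label{over}
If $\Delta\le G(K)$ and $G(R_w)\lesssim\Delta$ for some place $w$, then $\Delta$ is
$S'$-arithmetic for some $S'\ni w$.
\end{lem}

\begin{proof}
Let $\mathbb A$ be the ring of adeles away from $w$. By strong approximation~\cite{PrasadSA},
$G(K)$ is dense in $G(\mathbb A)$. So the closure $C$ of $\Delta\cap G(R_w)$ is a subgroup of
finite index in $\prod_{v\ne w}G(\mf o_v)$, and it is open. The closure of $\Delta$ is the open
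group $\bar\Delta=\Delta C$. We have $G(K)\cap\bar\Delta=\Delta\,(G(K)\cap C)$ and
$G(K)\cap C\le G(R_w)$. Hence $\Delta$ has finite index in $G(K)\cap\bar\Delta$.

Since $G$ is simply connected and isotropic, every proper normal subgroup of $G(K_v)$ is
central~\cite[Chapter~I]{Margulis}, and every proper open subgroup is compact~\cite{PrasadTits}.
Let $\Delta_v$ be the projection of $\bar\Delta$ to $G(K_v)$, and let $S_1$ be the set of $v\ne w$
with $\Delta_v=G(K_v)$. For $v\in S_1$ the group $\bar\Delta\cap G(K_v)$ is open and normal in
$G(K_v)$, so $G(K_v)\le\bar\Delta$. For the remaining $v$ the group $\Delta_v$ is compact. With
finitely many exceptions it contains $G(\mf o_v)$, and $G(\mf o_v)$ is a maximal compact
subgroup~\cite[3.2 and 3.9.1]{TitsLocal}. Therefore $\bar\Delta$ is the direct product of the
restricted product $\prod'_{v\in S_1}G(K_v)$ and a compact open subgroup of the complementary
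factor. It follows that $G(K)\cap\bar\Delta$ is $(S_1\cup\{w\})$-arithmetic.
\end{proof}

We use the following theorem of Raghunathan~\cite{Raghunathan}, see also~\cite{VenkyGen}. It
extends results of Vaserstein for classical groups and of Tits for Chevalley groups.
\emph{Let $G$ be simply connected, absolutely almost simple and of rank at least $2$ over a global
field, let $S$ be finite, and let $\mf b$ be a nonzero ideal of $R_S$. Then the principal
congruence subgroups of level $\mf b$ in $U(R_S)$ and $U^-(R_S)$ generate a subgroup of finite
index in $G(R_S)$.}

\begin{cor}\label{reduction}
Let $\Lambda\le G(K)$ and let $w$ be a place. If $\Lambda\cap U_\alpha(K)$ is open in the
$w$-congruence topology of $U_\alpha(K)$ for every $\alpha\in\Phi$, then $G(R_w)\lesssim\Lambda$.
\end{cor}

\begin{proof}
By the product decompositions of $U$ and $U^-$, the groups $\Lambda\cap U(K)$ and
$\Lambda\cap U^-(K)$ are open. Hence they contain principal congruence subgroups of $U(R_w)$ and
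$U^-(R_w)$.
\end{proof}

\section{Level computation}\label{LevelSec}

In this section and the next, $\Gamma$ is $S$-arithmetic and $\Lambda\le\Gamma$ is commensurated by
$\Gamma$. The \emph{levels} of $\Lambda$ are the additive groups
$$
A_\alpha=\{y\in\g_\alpha\mid x_\alpha(y)\in\Lambda\},\qquad\alpha\in\Phi_0.
$$
We shall show that one infinite level, for a root of suitable length, is enough to apply
Corollary~\ref{reduction}.

Let $(\gamma,\beta)$ be a basic pair of type $A_2$ or $B_2$. Put $H_0=1$ in the first case and
$H_0=U_{\gamma+2\beta}$ in the second. The group $H=U_\beta U_{\gamma+\beta}H_0$ is normalized by
$U_{\pm\gamma}$, and $H_0$ commutes with $H$ and with $U_{\pm\gamma}$. Let
$$
\pi\colon H(K)\to V(\gamma,\beta)=\g_\beta\oplus\g_{\gamma+\beta}
$$
be the quotient map by $H_0(K)$. By~\eqref{Chev}, conjugation by $x_{\pm\gamma}(y)$ induces on
$V(\gamma,\beta)$ the operator $1+\ad y$, which is the restriction of $\Ad(x_{\pm\gamma}(y))$. Put
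$$
M(\gamma,\beta)=\pi\bigl(\Lambda\cap H(K)\bigr),\qquad
B(\gamma,\beta)=M(\gamma,\beta)\cap\g_\beta .
$$
Thus $B(\gamma,\beta)$ consists of all $z$ with $x_\beta(z)\in\Lambda H_0(K)$, and it contains
$A_\beta$.

\begin{lem}\label{lift}
Write $M=M(\gamma,\beta)$ and $B=B(\gamma,\beta)$.
\begin{enumerate}
\item There is $s\in R_S\smallsetminus k$ with $sB\lesssim B$. If $M$ is infinite, then so is $B$.
\item Let $y\in\g_\gamma$. For virtually all $a\in R_S$ there is a subgroup $B'$ of finite index in
$B$ such that, for all $z\in B'$, we have $[ay,z]\in A_{\gamma+\beta}$ and, in type $B_2$, also
$Q(ay,z)\in A_{\gamma+2\beta}$.
\end{enumerate}
\end{lem}

\begin{proof}
The endomorphisms $\ph$ of $V(\gamma,\beta)$ with $\ph M\lesssim M$ form a ring. Take
$e\in\g_\gamma$ and $f\in\g_{-\gamma}$ as in Lemma~\ref{sl2}. Choose $b\in R_S\smallsetminus k$
such that $x_\gamma(be)$ and $x_{-\gamma}(bf)$ lie in $\Gamma$. These two elements commensurate
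$\Lambda\cap H(K)$, so the ring contains $b\ad e$ and $b\ad f$. The operators $b\ad f$ and
$b^2\ad f\ad e$ take values in $\g_\beta$. Hence the images of $M$ under them are $\lesssim B$. The
second operator is $b^2$ times the projection onto $\g_\beta$, so we may take $s=b^2$. The kernels
of the two operators intersect trivially. So if $M$ is infinite, then one of its two images is
infinite. This proves (1).

Apply Lemma~\ref{separate} to $s$, and put $y_1=a\sigma^{-1}y$. For virtually all $a$ the elements
$x_\gamma(dy_1)$, $d\in D$, lie in $\Gamma$. Let $\Lambda_1$ be the group attached to them
in~\eqref{basic}. The group $B_1$ of all $z$ with $x_\beta(z)\in\Lambda_1H_0(K)$ has finite index in
$B$. By (1), so does $B'=\{z\in B\mid Dz\subseteq B_1\}$. Since $H_0$ commutes with $U_\gamma$ and
$U_\beta$, we have $q(dy_1,d'z)\in\Lambda$ for all $d,d'\in D$ and $z\in B'$. Now
Lemma~\ref{separate} gives (2).
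\end{proof}

Call a $K$-linear map $\ph\colon\g_\alpha\to\g_\beta$ \emph{admissible} if
$a\ph(A_\alpha)\lesssim A_\beta$ for virtually all $a\in R_S$. Compositions and $K$-linear
combinations of admissible maps are admissible, because $\lambda R_S$ is commensurable with $R_S$
for every $\lambda\in K^*$.

\begin{lem}\label{bracket}
Suppose that $\alpha,\beta,\alpha+\beta\in\Phi_0$ and that $\Phi\cap(\Z\alpha+\Z\beta)$ has type
$A_2$ or $B_2$. Then $\ad y\colon\g_\beta\to\g_{\alpha+\beta}$ is admissible for every
$y\in\g_\alpha$.
\end{lem}

\begin{proof}
If $\alpha$ and $\beta$ have the same length, then
$(x_\alpha(ay),x_\beta(z))=x_{\alpha+\beta}(a[y,z])$, and we apply~\eqref{basic}
and~\eqref{inGamma}. If $\alpha$ is long and $\beta$ is short, we apply Lemma~\ref{lift}(2).

Let $\alpha$ be short and $\beta$ long. Then $(-\beta,\alpha+\beta)$ is a basic pair, and its group
$H_0$ is $U_{2\alpha+\beta}$. Put $B=B(-\beta,\alpha+\beta)$. By~\eqref{basic} and~\eqref{B2} we
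have $a[y,A_\beta]\lesssim B$ for virtually all $a$. Take $e\in\g_\beta$ and $f\in\g_{-\beta}$ as in
Lemma~\ref{sl2}. By Lemma~\ref{lift}(2) there are nonzero $b,b'\in R_S$ with
$b[f,B]\lesssim A_\alpha$ and $b'[e,A_\alpha]\lesssim A_{\alpha+\beta}$. Hence
$bb'B\lesssim A_{\alpha+\beta}$, and so $abb'[y,A_\beta]\lesssim A_{\alpha+\beta}$ for virtually
all $a$.
\end{proof}

If $G$ has absolute type $C$, then $\Phi_0=C_r$. In this case we call the short roots of $\Phi_0$
\emph{suitable}. For all other absolute types the suitable roots are the long ones.

\begin{lem}\label{Burnside}
If $\beta$ is suitable, then every endomorphism of $\g_\beta$ is admissible.
\end{lem}

\begin{proof}
Consider the roots $\alpha\in\Phi_0$ such that $\beta-\alpha\in\Phi_0$ and
$\Phi\cap(\Z\alpha+\Z\beta)$ has type $A_2$ or $B_2$. Let $\mathcal E$ be the $K$-algebra (without
an adjoined unit) generated by the operators $\ad y\ad y'$ on $\g_\beta$, where $y\in\g_\alpha$ and
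$y'\in\g_{-\alpha}$ for such $\alpha$. By Lemma~\ref{bracket} it suffices to prove that
$\mathcal E=\End\g_\beta$. This can be checked after extending scalars to $\bar K$, which we now do.

Choose a maximal torus containing $T$, and Chevalley vectors $e_\theta$ for the absolute roots
$\theta$. Let $\Theta$ be the set of absolute roots that restrict to $\beta$.

\emph{Types $A$, $D$, $E$.} Order the roots compatibly, so that $\beta$ is the highest root of
$\Phi$. Any $\theta\in\Theta$ can be moved to the highest absolute root by adding simple roots one
at a time. Each added root must restrict to zero, so each step is a reflection from the Weyl group
of $Z$. This group is therefore transitive on $\Theta$, and $\g_\beta$ is an irreducible
$Z$-module.

Choose a basic pair $(\beta,-\alpha)$ of type $A_2$ or $B_2$. The set of $y\in\g_\beta$ with
$[y,\g_{-\alpha}]=0$ is a $Z$-submodule. It is proper by Lemma~\ref{sl2}, so it is zero. Hence every
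$\theta\in\Theta$ is a sum $\eta+\eta'$ of roots restricting to $\alpha$ and $\beta-\alpha$. For
$\theta'\in\Theta$, neither $\theta'+\eta$ nor $\theta'+\eta'$ is a root. So the integers
$\langle\theta',\eta^\vee\rangle$ and $\langle\theta',\eta'^\vee\rangle$ lie in $\{0,1\}$, and they
are the eigenvalues of $\ad e_\eta\ad e_{-\eta}$ and $\ad e_{\eta'}\ad e_{-\eta'}$ on $e_{\theta'}$.
Their sum is $\langle\theta',\theta^\vee\rangle$, which equals $2$ exactly when $\theta'=\theta$.
Thus the product of the two operators is the coordinate projection onto the line of $e_\theta$.

It follows that $1\in\mathcal E$ and that every $\mathcal E$-submodule is spanned by root vectors.
The connected group $Z$ normalizes $\mathcal E$, so it preserves each of these finitely many
submodules. Hence $\mathcal E$ acts irreducibly, and Burnside's theorem applies.

\emph{Types $B_l$ $(l\ge3)$, $F_4$, $G_2$.} We use the list of indices in~\cite{TitsClass}. As
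$r\ge2$, the groups of types $F_4$ and $G_2$ are split. For $B_l$, restriction sends the standard
basis vectors $\teps_1,\dots,\teps_r$ to the standard basis $\eps_1,\dots,\eps_r$ for $\Phi=B_r$,
and sends the other $\teps_i$ to zero. In all cases $\Theta$ consists of one long root $\theta$,
and $\theta=\eta+\eta'$ for long absolute roots $\eta,\eta'$ with nonzero restrictions. For $B_l$
take $\teps_1+\teps_2=(\teps_1-\teps_3)+(\teps_2+\teps_3)$. The operator $\ad e_\eta\ad e_{-\eta}$
lies in $\mathcal E$ and is the identity on the line $\g_\beta$.

\emph{Type $C_l$.} By~\cite{TitsClass} there are disjoint nonempty sets of indices
$I_1,\dots,I_r$ such that $\teps_i$ restricts to $\eps_j$ for $i\in I_j$, and to zero if $i$ lies
in none of them. We may assume that $\beta=\eps_1+\eps_2$. Then $\g_\beta$ has the basis
$v_{ij}=e_{\teps_i+\teps_j}$, where $i\in I_1$ and $j\in I_2$. For $i,i'\in I_1$ the operator
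$\ad e_{\teps_i+\teps_{i'}}\ad e_{-2\teps_i}\in\mathcal E$ sends each $v_{ij}$ to $\pm v_{i'j}$ and
kills the basis vectors with a different first index. There are similar operators for the second
index. Their products give all matrix units.
\end{proof}

The next lemma replaces the fact that a nonzero subgroup of $\Z$ has finite index.

\begin{lem}\label{additive}
Let $w\in S$, and let $A$ be an additive subgroup of $K$ that is unbounded in $K_w$. If
$aA\lesssim A$ for virtually all $a\in R_S$, then $R_w\lesssim A$.
\end{lem}

\begin{proof}
Let the absolute value of $K_w$ have value group $\rho^{\Z}$, where $\rho>1$. Write $\xi\sim\xi'$
if $|\xi-\xi'|<|\xi|$. This is an equivalence relation on $K_w^*$ compatible with multiplication.
The group $\mf a=\{a\in R_w\mid aA\lesssim A\}$ has finite index in $R_w$, so it is cocompact in
$K_w$. Hence there is $m\ge1$ such that every $\xi\in K_w$ with $|\xi|\ge\rho^m$ is equivalent to an
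element of $\mf a$. Such a $\xi$ is a product of elements with absolute values in
$[\rho^m,\rho^{2m})$. Therefore $\xi\sim a_1\cdots a_j$, where all $a_i$ belong to the finite set
$$
Y=\{a\in\mf a\mid\rho^m\le|a|<\rho^{2m}\}.
$$

Choose a finite set $F\subseteq K$ with $aA\subseteq A+F$ for all $a\in Y$. Choose $b_0\in A$ with
$|b_0|>|f|$ for all $f\in F$, and let $J$ be the $R_w$-module generated by $b_0$ and $F$. Given
$a_1,\dots,a_j\in Y$, write successively $a_ib_{i-1}=b_i+f_i$ with $b_i\in A$ and $f_i\in F$. By
induction, $b_i\in A\cap J$, $|b_i|\ge|b_0|$ and $b_i\sim a_ib_{i-1}$. Thus
$b_j\sim a_1\cdots a_jb_0$.

We have shown that any element of absolute value at least $\rho^m|b_0|$ can be made smaller by
subtracting an element of $A\cap J$. So every coset of $A\cap J$ in $J$ meets the finite set
$\{\xi\in J\mid|\xi|<\rho^m|b_0|\}$. Hence $J\lesssim A$, and $J$ is commensurable with $R_w$.
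\end{proof}

We say that a level $A_\alpha$ is \emph{$w$-large} if $L\lesssim A_\alpha$ for some, and hence every,
$w$-lattice $L\subseteq\g_\alpha$.

\begin{lem}\label{large}
Suppose that $S$ is finite and that $A_\alpha$ is infinite for a suitable root $\alpha$. Then there
is $w\in S$ such that all levels of $\Lambda$ are $w$-large.
\end{lem}

\begin{proof}
Choose a linear form $\lambda$ on $\g_\alpha$ such that $A=\lambda(A_\alpha)$ is infinite. The group
$A$ lies in a fractional ideal of $R_S$, which is discrete in $\prod_{v\in S}K_v$. So $A$ is
unbounded at some $w\in S$. For each $y\in\g_\alpha$ the map $z\mapsto\lambda(z)y$ is admissible by
Lemma~\ref{Burnside}. That is, $aAy\lesssim A_\alpha$ for virtually all $a$. Taking $\lambda(y)=1$
and applying $\lambda$, we get $aA\lesssim A$. By Lemma~\ref{additive}, $R_w\lesssim A$. Letting $y$
run over a basis, we see that $A_\alpha$ is $w$-large.

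Now let $(\gamma,\beta)$ be a basic pair. Fix $s\in R_w\smallsetminus k$, and take $\sigma$ and $D$
from Lemma~\ref{separate}.

(a) \emph{If $A_\gamma$ is $w$-large, then so is $A_{\gamma+\beta}$.} Let $L$ be a $w$-lattice in
$\g_\gamma$. By~\eqref{inGamma} there is a basis $\{z_i\}$ of $\g_\beta$ with
$x_\beta(Dz_i)\subseteq\Gamma$. By~\eqref{basic}, all the elements $q(dy,d'z_i)$ with $d,d'\in D$
lie in $\Lambda$ when $y$ belongs to a certain subgroup of finite index in $L$. Hence
$\sum_i\sigma[L,z_i]\lesssim A_{\gamma+\beta}$. This sum is a $w$-lattice by Lemma~\ref{sl2}(1).

(b) \emph{If the pair has type $B_2$ and $A_\beta$ is $w$-large, then so is $A_{\gamma+2\beta}$.}
Let $R'$ be the ring of $p$-th powers of elements of $R_w$. Then $R_w$ is a finitely generated
$R'$-module. Let $y_1,\dots,y_m$ generate a $w$-lattice $L\subseteq\g_\gamma$ over $R'$. After
rescaling $L$ we may assume that $x_\gamma(Dy_i)\subseteq\Gamma$. Fix $0\ne z\in\g_\beta$.
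By~\eqref{basic} and Lemma~\ref{separate} there is a subgroup $I$ of finite index in $R_w$ such
that
$$
t^2\sigma Q(y_i,z)=\sigma Q(y_i,tz)\in A_{\gamma+2\beta}\qquad\text{for all }t\in I\text{ and all }i.
$$
Let $I'$ be the additive group generated by the squares of elements of $I$. If $p=2$, then $I'$ has
finite index in $R'$. If $p\ne2$, then $I'\supseteq2tI$ for every $t\in I$, so $I'$ has finite index
in $R_w$. In both cases $R'\lesssim I'$. Hence $\sigma Q(L,z)\lesssim A_{\gamma+2\beta}$, and
$\sigma Q(L,z)$ is a $w$-lattice by Lemma~\ref{sl2}(2).

If $\Phi_0\ne C_r$, then $\alpha$ is long, and the long roots form an irreducible system of rank
$r$. Repeated use of (a) reaches all long roots and then all short ones. If $\Phi_0=C_r$, then (a)
and (b) lead in both directions between a long root and any short root at an acute angle to it.
These moves connect all of $\Phi_0$.
\end{proof}

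It remains to pass from subgroups of finite index to congruence subgroups.

\begin{lem}\label{open}
If $w\in S$ and all levels of $\Lambda$ are $w$-large, then $G(R_w)\lesssim\Lambda$.
\end{lem}

\begin{proof}
We first prove the following claim. \emph{Let $\Delta\le G(K)$ have $w$-large levels. Suppose that
for each long root $\gamma$ there is a $w$-lattice $L_\gamma$ such that $x_\gamma(L_\gamma)$
commensurates $\Delta$. Then every level of $\Delta$ contains a $w$-lattice.}

Let $(\gamma,\beta)$ be a basic pair, and take $s\in R_w\smallsetminus k$, $\sigma$ and $D$ as in
Lemma~\ref{separate}. As $x_\gamma(L_\gamma)\lesssim\Delta$, the group $\Delta$ has only finitely
many conjugates under $x_\gamma(L_\gamma)$. Their intersection $\Delta_1$ has finite index in
$\Delta$. So the vectors $z$ with $x_\beta(Dz)\subseteq\Delta_1$ span $\g_\beta$. For such $z$ we
have $q(dy,d'z)\in\Delta$ for \emph{all} $y\in L_\gamma$ and $d,d'\in D$. Therefore the level of
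$\Delta$ at $\gamma+\beta$ contains $\sigma[L_\gamma,z]$. In type $B_2$ the level at $\gamma+2\beta$
contains $\sigma Q(L_\gamma,z)$. By Lemma~\ref{sl2} these levels contain $w$-lattices. Every root of
$\Phi_0$ arises in one of these two ways, and the claim follows.

The claim applies to $\Delta=\Gamma$, which is commensurated by $G(K)$. Its conclusion for $\Gamma$
shows that it also applies to $\Delta=\Lambda$. So $\Lambda\cap U_\alpha(K)$ is open for all
$\alpha\in\Phi_0$. By Corollary~\ref{reduction} we only have to consider the roots $\pm\eps_i$ of
$\Phi=BC_r$. By symmetry it suffices to treat $\eps_1$.

Put $\alpha=\eps_1-\eps_2$. Let $u\in U_{\eps_2}(K)$ have image $\bar u$ in $\g_{\eps_2}$. The
commutator formula reads
$$
(x_\alpha(y),u)=\nu_u(y)\,x_{\eps_1+\eps_2}(\mu_u(y)).
$$
Here $\nu_u\colon\g_\alpha\to U_{\eps_1}$ and $\mu_u$ are $K$-morphisms with $\nu_u(0)=1$ and
$\mu_u(0)=0$, and the image of $\nu_u(y)$ in $\g_{\eps_1}$ is $[y,\bar u]$. By continuity there is a
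$w$-lattice $L\subseteq A_\alpha$, depending on $u$, with $\mu_u(L)\subseteq A_{\eps_1+\eps_2}$. If
$u\in\Gamma$, then by~\eqref{basic} we have $\nu_u(y)\in\Lambda$ for $y$ in a subgroup of finite
index in $L$. If $u\in\Lambda$, this holds for all $y\in L$.

Take elements $u\in\Gamma\cap U_{\eps_2}(K)$ whose images form a basis of $\g_{\eps_2}$, and one
nonzero $y$ that works for all of them. Lemma~\ref{sl2}(1) shows that the image of
$\Lambda\cap U_{\eps_1}(K)$ spans $\g_{\eps_1}$. The same is then true for $\eps_2$. So we may choose
$u_1,\dots,u_m\in\Lambda\cap U_{\eps_2}(K)$ whose images form a basis. Fix $0\ne e\in\g_\alpha$. The
vectors $[e,\bar u_i]$ form a basis of $\g_{\eps_1}$. Hence
$$
(t_1,\dots,t_m,z)\mapsto\nu_{u_1}(t_1e)\cdots\nu_{u_m}(t_me)\,x_{2\eps_1}(z)
$$
is a $K$-isomorphism of an affine space onto the variety $U_{\eps_1}$. It maps a neighbourhood of
zero into $\Lambda$, so $\Lambda\cap U_{\eps_1}(K)$ is open.
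\end{proof}

\section{Extraction of unipotents}

For a normal subgroup one extracts a root unipotent from any noncentral element of a proper
parabolic subgroup. For a commensurated subgroup we need an element all of whose positive powers
are equally useful.

\begin{lem}\label{extraction}
Let $(\gamma,\beta)$ be a basic pair of type $A_2$ or $B_2$. Suppose that $\Lambda$ contains an
element $c\in\langle U_\gamma(K),U_{-\gamma}(K)\rangle$ that acts on $V=V(\gamma,\beta)$ with
infinite order. Then $G(R_w)\lesssim\Lambda$ for some $w\in S$.
\end{lem}

\begin{proof}
A positive power of $c$ lies in $G(R_S)$, and hence in $G(R_{S_0})$ for a finite nonempty
$S_0\subseteq S$. Replace $c$ by this power, and intersect $\Gamma$ and $\Lambda$ with $G(R_{S_0})$.
Thus we may assume that $S$ is finite.

We use the notation of Lemma~\ref{lift}. The set $\pi(\Gamma\cap H(K))$ spans $V$. So there is
$u\in\Gamma\cap H(K)$ such that $\pi(u)$ has an infinite orbit under $c$. By~\eqref{basic} there is
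$m\ge1$ with $(u,c^{mj})\in\Lambda\cap H(K)$ for all $j\in\Z$. The vectors
$$
\pi\bigl((u,c^{mj})\bigr)=\pi(u)-\Ad(c)^{mj}\pi(u)
$$
are pairwise distinct. Hence $M$ is infinite, and so is $B$.

Apply Lemma~\ref{lift}(2) with $ay\ne0$. The map $\ad(ay)$ is injective on $\g_\beta$, so
$A_{\gamma+\beta}$ is infinite. In type $A_2$ the root $\gamma+\beta$ is long and $\Phi_0\ne C_r$, so
this root is suitable.

In type $B_2$ the root $\gamma+\beta$ is short. We show that the long root $\gamma+2\beta$ has an
infinite level too. Since $sB'\lesssim B'$, for every $N$ there is a nonzero $z\in B'$ such that
$sz,\dots,s^Nz\in B'$. Then $A_{\gamma+2\beta}$ contains the vectors $s^{2j}Q(ay,z)$ for
$0\le j\le N$. They are pairwise distinct, because $Q(ay,z)\ne0$ by Lemma~\ref{sl2}(2).

In both cases a suitable root has an infinite level. Now apply Lemmas~\ref{large} and~\ref{open}.
\end{proof}

\section{A good element for the generic element}

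Let $\delta$ be the highest root of $\Phi$. It is a long root of $\Phi_0$. Fix a basic pair
$(\delta,\beta)$ of type $A_2$ or $B_2$, and put $V=V(\delta,\beta)$. The generic element
$g\in G(K[G])$ corresponds to the identity map of the affine algebra $K[G]$. Over the ring
$K[\Omega]$ it has a unique decomposition
$$
g=un_0zu',\qquad u,u'\in U(K[\Omega]),\quad z\in Z(K[\Omega]).
$$
A point $h\in\Omega(K)$ is a homomorphism $K[\Omega]\to K$, and it sends $g$ to $h$. We write
$u(h)$, $c(h)$ and so on for the images of other objects under this homomorphism.

The good elements of~\cite{Stepanov} are conjugates of root elements by the factor $u$. Since $U$
centralizes $U_\delta$, such a conjugate of an element of $U_\delta(K)$ does not depend on $g$.

\begin{lem}\label{generic}
Let $x=x_\delta(e)$, where $0\ne e\in\g_\delta$. There is a nonempty open subset
$\Omega'\subseteq\Omega$ such that for every $h\in\Omega'(K)$
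$$
(x,h)=u(h)\,c(h)\,u(h)^{-1},
$$
where $c(h)\in U_\delta(K)U_{-\delta}(K)$ acts on $V$ with infinite order.
\end{lem}

\begin{proof}
Put $e'=-\Ad(n_0z)e\in\g_{-\delta}\otimes_KK[\Omega]$. As $u$ and $u'$ commute with $x$, we have
$$
(x,g)=x\cdot u\,x_{-\delta}(e')\,u^{-1}=ucu^{-1},\qquad c=x_\delta(e)\,x_{-\delta}(e').
$$
Let $E\colon\g_\beta\to\g_{\delta+\beta}$ and $E'\colon\g_{\delta+\beta}\to\g_\beta$ be the maps
$\ad e$ and $\ad e'$, with scalars extended to $K[\Omega]$. With respect to the decomposition
$V=\g_{\delta+\beta}\oplus\g_\beta$ we have
$$
\Ad(c)-1=\begin{pmatrix}EE'&E\\E'&0\end{pmatrix}.
$$
The determinant of this operator is $\tau=\pm\det(EE')\in K[\Omega]$. By Lemma~\ref{sl2}(1),
applied to $\delta$ and to $-\delta$, both $E$ and $E'(n_0)$ are bijective. So $\tau(n_0)\ne0$. For
$t\in T$ we have $\tau(n_0t)=\delta(t)^{\dim\g_\beta}\tau(n_0)$, and hence $\tau$ is not constant.
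Therefore the equation
$$
\prod_{a\in k}(\tau-a)=0
$$
defines a proper closed subscheme of $\Omega$. Let $\Omega'$ be its complement.

If $h\in\Omega(K)$ and $c(h)$ acts on $V$ with finite order, then its eigenvalues are roots of
unity. In that case $\tau(h)\in K$ is algebraic over $\F_p$. So $\tau(h)\in k$ and
$h\notin\Omega'(K)$.
\end{proof}

\section{Proof of the standard description}

\begin{thm}\label{main}
Let $K$ be a global field of positive characteristic, and let $G$ be a connected, simply connected,
absolutely almost simple $K$-group of $K$-rank at least $2$. Let $S$ be a nonempty set of places of
$K$ and $\Gamma\le G(K)$ an $S$-arithmetic group. If an infinite subgroup $\Lambda\le G(K)$ is
commensurated by $\Gamma$, then $\Lambda$ is $S'$-arithmetic for a unique nonempty set of places
$S'$. If $\Lambda\le\Gamma$, then $S'\subseteq S$.
\end{thm}

\begin{proof}
By~\eqref{inGamma}, an $S'$-arithmetic group is unbounded in $G(K_v)$ exactly for $v\in S'$. This
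gives the uniqueness and the last assertion.

The group $\langle\Gamma,\Lambda\rangle$ commensurates $\Lambda$. By Lemma~\ref{over} it is
$S_1$-arithmetic for some $S_1$. So for the existence of $S'$ we may assume that
$\Lambda\le\Gamma$.

Choose $1\ne x\in\Gamma\cap U_\delta(K)$, and take $\Omega'$ from Lemma~\ref{generic}. By
Lemma~\ref{dense}, the group $\Lambda\cap x^{-1}\Lambda x$ contains an element $h\in\Omega'(K)$.
Then $(x,h)\in\Lambda$. Hence $c(h)$ belongs to $\Lambda'=u(h)^{-1}\Lambda u(h)$, which is a
commensurated subgroup of the $S$-arithmetic group $u(h)^{-1}\Gamma u(h)$. By
Lemma~\ref{extraction} we have $G(R_w)\lesssim\Lambda'$ for some place $w$. By Lemma~\ref{over} the
group $\Lambda'$ is $S'$-arithmetic for some $S'$, and then so is its conjugate $\Lambda$.
\end{proof}

\begin{cor}
Let $G$ be as in Theorem~\ref{main}, and let $\Gamma\le G(K)$ be commensurable with $G(R_w)$ for one
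place $w$. For example, $\Gamma=\SL_n(\F_q[t])$ with $n\ge3$. Then every homomorphism $\ph$ from
$\Gamma$ to a totally disconnected locally compact group either has relatively compact image, or
has finite kernel and discrete image.
\end{cor}

\begin{proof}
The target has a compact open subgroup $C$, and $\ph^{-1}(C)$ is commensurated by $\Gamma$. By
Theorem~\ref{main}, $\ph^{-1}(C)$ has finite index or is finite. These two cases give the two
alternatives.
\end{proof}

\begin{cor}
The Margulis--Zimmer conjecture holds over every global function field for all groups of absolute
type $B_l$ $(l\ge3)$, $C_l$ $(l\ge4)$, $D_l$ $(l\ge6)$, $E_7$, $E_8$, $F_4$ and $G_2$.
\end{cor}

\begin{proof}
By Harder's theorem~\cite{Harder}, an anisotropic semisimple group over a global function field has
only factors of type $A$. This excludes $K$-rank $0$. A central division algebra of exponent at most
$2$ over $K$ has degree at most $2$. So by the tables in~\cite{TitsClass}, a group of one of the
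listed types and of $K$-rank $1$ would have in its anisotropic kernel a factor of type $B_{l-1}$,
$C_{l-2}$, $D_m$ $(m\ge4)$, $E_6$, $E_7$ or $B_3$. Harder's theorem excludes this as well. Hence
the $K$-rank is at least $2$, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
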